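\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sf}{\mathbb S}
\newcommand{\CC}{\mathscr C}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\mathrm D}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm R}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2.}}

\title{Ricci-pinched Asymptotically Conical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hamilton's pinching conjecture, now a theorem in dimension three, fails in every dimension $n\geq4$, even for manifolds with bounded curvature and Euclidean Volume Growth. For $n\neq5$ our examples are Asymptotically Conical. They all derive from a complete nonflat four-manifold with nonnegative Ricci curvature that is isometric to a flat cone outside a compact set. We build it from a harmonic potential on a singular three-dimensional space.
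\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

How much of a complete manifold with nonnegative Ricci curvature can be read from the behaviour of its potentials at infinity? Monotonicity formulas along level sets turn asymptotic information into sharp geometric statements, such as the Willmore and Minkowski Inequalities of \cite{AFM,BFM1}. On Asymptotically Conical manifolds that information was worked out by Benatti, Fogagnolo and Mazzieri \cite{BFM2}, who found the leading terms of the $p$-capacitary potentials and of the weak Inverse Mean Curvature Flow.

One of the main tests for these methods has been Hamilton's pinching conjecture. A Riemannian manifold $(M,g)$ with scalar curvature $\Sc$ is \emph{Ricci-pinched} if, for some $\varepsilon>0$,
\begin{equation}\label{eq:pinched}
\Ric\geq\varepsilon\,\Sc\,g\geq0 .
\end{equation}
The conjecture \cite[Conjecture 3.39]{CLN} states that a complete Ricci-pinched three-manifold is compact or flat. It was proved with the Ricci flow by Chen and Zhu \cite{CZ}, Lott \cite{Lot}, Deruelle, Schulze and Simon \cite{DSS1}, and finally Lee and Topping \cite{LT1}, under successively weaker assumptions. When the volume growth is fast enough there are short proofs by level sets. They use the Inverse Mean Curvature Flow \cite{HK}, the harmonic potential \cite{BMOP} or the $p$-capacitary potentials \cite{BLOP}; see also \cite{CXZ}.

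In dimension $n\geq4$ there are nonflat Ricci-flat manifolds, and the question becomes the following.
\begin{center}
\emph{Is every complete noncompact Ricci-pinched manifold Ricci-flat?}
\end{center}
Positive results are known under stronger pinching conditions, which involve the full curvature tensor; see \cite{NW,LT2,DSS2} for these and for the history of the problem. The case of Euclidean Volume Growth is the central one in dimension three, and it is also the one where potentials are best understood. We prove that the answer is negative already in this case, in all dimensions $n\geq4$.

We first fix some terminology. A complete $n$-manifold with $\Ric\geq0$ has \emph{Euclidean Volume Growth} if its balls of radius $r$ have volume at least $cr^n$ for some $c>0$. As in \cite{BFM2}, it is \emph{$\CC^k$-Asymptotically Conical} if the complement of a bounded open set is diffeomorphic to $[1,+\infty)\times L$, where the \emph{link} $(L,g_L)$ is a smooth closed manifold, and
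\[
\sum_{i=0}^k\rho^i\,\big|\D^{i}_{\hat g}(g-\hat g)\big|_{\hat g}=o(1)\quad\text{as }\rho\to+\infty,\qquad \hat g=\dd\rho^2+\rho^2g_L .
\]

\begin{theorem}[Ricci-pinched manifolds with Euclidean Volume Growth]\label{thm:main}
For every $n\geq4$ there are $\varepsilon>0$ and a smooth, connected, complete, noncompact Riemannian $n$-manifold without boundary, with bounded curvature and Euclidean Volume Growth, such that
\[
\Ric\geq\varepsilon\,\Sc\,g>0
\]
at every point. If $n\neq5$, the manifold can be chosen $\CC^k$-Asymptotically Conical for every $k$ and such that
\begin{equation}\label{eq:asymptotic-pinching}
\Ric\geq\Big(\frac1{2(n-1)}-o(1)\Big)\Sc\,g\qquad\text{as }\rho\to+\infty .
\end{equation}
\end{theorem}

The radial Ricci curvature of a cone vanishes. Hence \eqref{eq:pinched} forces the asymptotic cone to be Ricci-flat, and so flat when $n=4$. The difficulty is to fill in such a cone with nonnegative Ricci curvature that is positive somewhere. Our second result does this without changing the cone near infinity at all.

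\begin{theorem}[Nonnegative Ricci curvature with a flat end]\label{thm:flat}
There are a group $\Gamma\subset\mathrm{SO}(4)$ of order $56$ acting freely on $\Sf^3$ and a smooth, connected, complete, Ricci-pinched four-manifold $(M,g)$ with the following properties. The Ricci tensor is positive definite on a nonempty open set, and the complement of a compact subset of $M$ is isometric to the complement of a ball about the vertex of the flat cone $\R^4/\Gamma$.
\end{theorem}

In particular, no decay assumption on the curvature can restore the conjecture in dimension four. Theorem \ref{thm:flat} also bears on our opening question. For the domain bounded by a large cross-section $\{\rho=\rho_0\}$, the $p$-capacitary potentials, $1<p<4$, and the Inverse Mean Curvature Flow are exactly
\[
u_p=(\rho/\rho_0)^{-\frac{4-p}{p-1}},\qquad w=3\log(\rho/\rho_0).
\]
The remainders in the expansions of \cite{BFM2} vanish identically and the level sets meet no curvature, although $M$ is not Ricci-flat. By the Bishop--Gromov Theorem this cannot happen when $\Gamma$ is trivial.

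The constant in \eqref{eq:asymptotic-pinching} is the best possible.

\begin{proposition}[Optimality of the pinching at infinity]\label{prop:optimal}
Let $(M,g)$ be $\CC^2$-Asymptotically Conical, of dimension $n\geq3$. If $\Ric\geq\frac{1}{2(n-1)}\Sc\,g$ outside a compact set, then $g$ is Ricci-flat outside a compact set.
\end{proposition}

We are not aware of an earlier negative answer to the question in dimension four, nor of one with Euclidean Volume Growth in any dimension. The closest constructions we know are of two kinds. The first consists of manifolds with $\Ric\geq0$ asymptotic to a cone over a sufficiently small link, as in the work of Perelman \cite{Per} and, for the links $\Sf^3/\Gamma$, of Zhou \cite{Zho}. Those cones are not Ricci-flat. The second consists of manifolds asymptotic to $\R^4/\Gamma$ that are Ricci-flat \cite{EH,GH,Kro} or scalar-flat \cite{LeB}.

Our starting point is the Gibbons--Hawking ansatz \cite{GH}, which produces a four-dimensional metric from a positive harmonic function on a three-dimensional base. We apply it over a curved base, whose Ricci tensor it inherits. The base agrees with the flat orbifold $\R^3/(\Z_2\times\Z_2)$ near infinity. Its three singular half-lines end at three different conical points instead of meeting, and this leaves room for positive curvature between them. The circle bundle in the ansatz resolves the half-lines. The conical points are removed with a Calabi metric \cite{Cal} and with Deruelle's expanding solitons \cite{Der}. The gluing errors are absorbed by conformal deformations, following an idea of Aubin \cite{Aub} and Ehrlich \cite{Ehr}.

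\medskip
\noindent\textbf{Summary.} Section \ref{sec:prel} collects the conformal deformations and the model metrics that we need. Section \ref{sec:flat} contains the construction of the base, the asymptotic analysis of its harmonic potential and the proof of Theorem \ref{thm:flat}. In Section \ref{sec:pinched} we deduce Theorem \ref{thm:main} and prove Proposition \ref{prop:optimal}.

\section{Preliminary results on metrics with nonnegative Ricci curvature}\label{sec:prel}

We say that a metric has \emph{quasi-positive} Ricci curvature if $\Ric\geq0$ everywhere and $\Ric$ is positive definite at some point. In this section $X$ is a connected noncompact manifold without boundary, and metrics on $X$ need not be complete.

\subsection{Conformal deformations}
For a smooth function $f$ on an $n$-manifold, set
\[
\LL_gf=(n-2)\,\D^2f+(\Delta f)\,g .
\]
For $t>0$ we have
\begin{equation}\label{eq:conformal}
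\Ric(\ee^{-2tf}g)=\Ric(g)+t\,\LL_gf+(n-2)\,t^2\big(\dd f^2-|\dd f|^2g\big).
\end{equation}
Consequently, at points where $\LL_gf\geq c\,|\dd f|^2g$ with $c>0$, and for $t\leq c/(2n)$,
\begin{equation}\label{eq:conformal2}
\Ric(g)+\tfrac t2\,\LL_gf\ \leq\ \Ric(\ee^{-2tf}g)\ \leq\ \Ric(g)+t\,\LL_gf .
\end{equation}
Aubin \cite{Aub} and Ehrlich \cite{Ehr} showed that positive Ricci curvature can be spread from a single point. We need a version that is stable under perturbations of the metric.

\begin{lemma}\label{lem:spread}
Let $(X,g)$ have dimension $n\geq2$, let $K\subset X$ be compact and let $B\subset X$ be a closed coordinate ball. There are a nonnegative $f\in\CC^\infty_c(X)$, positive on $K\cup B$, and $c>0$ such that
\[
\LL_{g'}f\geq c\,\big(|\dd f|^2+|\LL_{g'}f|\big)\,g'\quad\text{on }X\smallsetminus B,\qquad
\LL_{g'}f\geq c\,g'\quad\text{on }K\smallsetminus B
\]
for every metric $g'$ sufficiently $\CC^1$-close to $g$ on the support of $f$.
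\end{lemma}

\begin{proof}
Take a compact connected domain $D$ with smooth boundary whose interior contains $K\cup B$. Let $\psi$ be a Morse function on $D$ that is positive in the interior, with $\psi=0$ and $\dd\psi\neq0$ on $\partial D$. After composing with a diffeomorphism supported in the interior of $D$, we may assume that its finitely many critical points lie in the interior of $B$. Then $|\dd\psi|$ is bounded away from zero on $D\smallsetminus B$.

Put $f=\ee^{-\Lambda/\psi}$ in the interior of $D$ and $f=0$ elsewhere. In the interior of $D$,
\begin{align*}
|\dd f|^2&=f^2\Lambda^2\psi^{-4}|\dd\psi|^2,\\
\LL_{g'}f&=f\Lambda^2\psi^{-4}\big[(n-2)\,\dd\psi^2+|\dd\psi|^2g'+O(\Lambda^{-1})\big],
\end{align*}
uniformly for $g'$ in a $\CC^1$-neighbourhood of $g$. Since $f\leq1$, it suffices to fix $\Lambda$ large.
\end{proof}

\begin{proposition}[Absorption of gluing errors]\label{prop:absorb}
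Let $(X,g)$ have quasi-positive Ricci curvature and let $K\subset X$ be compact. Let $(X_j,g_j)$ be Riemannian manifolds or orbifolds. Suppose that every precompact open subset of $X$ is identified, for large $j$, with an open subset of $X_j$, and that
\[
g_j\to g\ \text{ in }\CC^2_{\rm loc}(X),\qquad \Ric(g_j)\geq0\ \text{ on }X_j\smallsetminus K .
\]
Then there is $h\in\CC_c^\infty(X)$ such that $\ee^{-2h}g_j$ has quasi-positive Ricci curvature on $X_j$ for all large $j$. If a finite group acts isometrically on $(X,g)$ and preserves $K$, then $h$ can be chosen invariant.
\end{proposition}

\begin{proof}
Choose a ball $B$ on which $\Ric(g)>0$, take $f$ and $c$ from Lemma \ref{lem:spread}, and set $h=tf$. Fix $t\leq c/(2n)$ so small that $\Ric(\ee^{-2h}g)>0$ on $B$. Then $\Ric(\ee^{-2h}g_j)>0$ on $B$ for large $j$. By \eqref{eq:conformal2}, this Ricci tensor is at least $(tc/2-o(1))g_j$ on $K\smallsetminus B$, and it is nonnegative outside $K\cup B$.

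For the last claim, replace $f$ by the sum of its translates and $B$ by the union of its translates. The two inequalities $\LL f\geq c|\dd f|^2g'$ and $\LL f\geq cg'$ used above persist with a smaller $c$.
\end{proof}

\subsection{Deformations of conical ends}
On an $n$-dimensional cone $\hat g=\dd\rho^2+\rho^2g_L$ we have
\begin{equation}\label{eq:powers}
\LL_{\hat g}\,\rho^a=\rho^{a-2}\big[(n-1)a^2\,\dd\rho^2+a(a+2n-4)\,\rho^2g_L\big].
\end{equation}
In dimension four this is positive definite for $a>0$ and for $a<-4$. We use it to make a metric exactly conical, either near a vertex or near infinity. For a positive function $u$ of $\rho$, we write $T=O_2(u)$ if $\sum_{i\leq2}\rho^i|\D_{\hat g}^iT|_{\hat g}=O(u)$, and we define $o_2(u)$ in the same way.

\begin{lemma}[Straightening an end]\label{lem:straight}
Let $(X,g)$ be four-dimensional with quasi-positive Ricci curvature. Let $\hat g$ be a cone metric with closed link and $\Ric(\hat g)\geq0$. Suppose that an end $E$ of $X$ is identified with $\{0<\rho<\rho_0\}$ or with $\{\rho>\rho_0\}$. Set $u=\rho$ in the first case and $u=\rho^{-5}$ in the second, and assume that
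\[
g-\hat g=o_2(u)\qquad\text{as }u\to0 .
\]
Then $X$ has a metric with quasi-positive Ricci curvature that is a constant multiple of $\hat g$ where $u$ is small and equals $g$ outside the union of $E$ and a compact set.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,+\infty)$. Put $g_\delta=\hat g+\chi(u/\delta)(g-\hat g)$ on $E$, and $g_\delta=g$ elsewhere. Then $\Ric(g_\delta)\geq0$ outside $\{\delta\leq u\leq2\delta\}$, while on that set
\begin{equation}\label{eq:cuterror}
\Ric(g_\delta)\geq-o(1)\,u\rho^{-2}g_\delta\qquad\text{as }\delta\to0 .
\end{equation}
Fix a ball $B$ on which $\Ric(g)>0$. By \eqref{eq:powers}, $\LL_{\hat g}u\geq3u\rho^{-2}\hat g$. We can therefore fix $u_0$ so small that $\{u\leq2u_0\}\subset E$ misses $B$ and, for all $\delta<u_0/2$,
\[
\LL_{g_\delta}u\geq u\rho^{-2}g_\delta\geq|\dd u|^2g_\delta\qquad\text{on }\{u\leq u_0\}.
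\]
Let $\zeta_\delta$ be smooth, convex and constant near $0$, with $\zeta_\delta(u)=u$ for $u\geq\delta$. Then $0\leq\zeta_\delta'\leq1$, and $v_\delta=\zeta_\delta(u)$ satisfies
\begin{equation}\label{eq:vdelta}
\LL_{g_\delta}v_\delta\geq\zeta_\delta'(u)\,u\rho^{-2}g_\delta\geq|\dd v_\delta|^2g_\delta\qquad\text{on }\{u\leq u_0\}.
\end{equation}
Extend $v_\delta$ to $X$ by cutting it off in $K=\{u_0\leq u\leq2u_0\}$, independently of $\delta$.

Take $f$ from Lemma \ref{lem:spread} for $g$, $K$ and $B$. For small $\delta$ we have $g_\delta=g$ on the support of $f$. If the constant $A$ is large, $h=v_\delta+Af$ satisfies $\LL_{g_\delta}h\geq g_\delta$ on $K$. Together with \eqref{eq:vdelta}, this gives $\LL_{g_\delta}h\geq c|\dd h|^2g_\delta$ on $X\smallsetminus B$, with $A$ and $c$ independent of $\delta$. Fix $t>0$, again independently of $\delta$, so that \eqref{eq:conformal2} applies outside $B$ and $\Ric(\ee^{-2th}g_\delta)>0$ on $B$. On $\{\delta\leq u\leq2\delta\}$ the gain in \eqref{eq:conformal2} is at least $\frac t2u\rho^{-2}g_\delta$, which dominates \eqref{eq:cuterror} for small $\delta$. Hence $\ee^{-2th}g_\delta$ is the required metric.
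\end{proof}

\begin{lemma}[Pinching a Ricci-flat end]\label{lem:pinch}
Let $g=\dd r^2+g_r$ be a Ricci-flat metric of dimension $n$ on $[0,+\infty)\times L$, with $L$ closed and $|\D^2r|\to0$ as $r\to+\infty$. Let $v=\ee^{-\Lambda r}$ with $\Lambda$ large. Then $\LL_gv\geq\frac12|\dd v|^2g>0$. For all small $t>0$, the metric $\ee^{-2tv}g$ has positive Ricci curvature, is Ricci-pinched, and satisfies \eqref{eq:asymptotic-pinching} as $r\to+\infty$.
\end{lemma}

\begin{proof}
We have $|\dd v|^2=\Lambda^2v^2$ and
\[
\LL_gv=\Lambda^2v\,\big[(n-2)\,\dd r^2+g+O(\Lambda^{-1}|\D^2r|)\big].
\]
The tensor $(n-2)\dd r^2+g$ has least eigenvalue $1$ and trace $2(n-1)$. The claims follow from \eqref{eq:conformal} and \eqref{eq:conformal2}.
\end{proof}

\subsection{The Gibbons--Hawking ansatz over a curved base}
All our circle bundles have structure group $\R/2\pi\Z$. The next lemma is the ansatz of \cite{GH} when the base is flat. In general it is a case of the classical reduction of the Ricci tensor along a Killing field; see \cite{Ger}.

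\begin{lemma}\label{lem:GH}
Let $U>0$ be harmonic on an oriented three-manifold $(N,\gamma)$. Let $\theta$ be a connection form on a circle bundle over $N$, with $\dd\theta=*\dd U$. Then the Ricci tensor of
\begin{equation}\label{eq:GH}
g=U\gamma+U^{-1}\theta^2
\end{equation}
is the pull-back of $\Ric(\gamma)$.
\end{lemma}

\begin{proof}
Write $g=\tilde\gamma+\ee^{2\phi}\theta^2$, with $\phi=-\frac12\log U$ and $\tilde\gamma=\ee^{-2\phi}\gamma$, and put $F=\dd\theta$. Let $e_0$ be the unit vertical vector. With all operations taken with respect to $\tilde\gamma$, the vertical and horizontal components of the Ricci tensor are
\begin{align*}
\Ric_{00}&=-\ee^{-\phi}\tilde\Delta\ee^{\phi}+\tfrac14\ee^{2\phi}F_{ij}F^{ij},\\
\Ric_{ij}&=\Ric(\tilde\gamma)_{ij}-\ee^{-\phi}\tilde\D^2_{ij}\ee^\phi-\tfrac12\ee^{2\phi}F_{ik}F_j{}^k .
\end{align*}
The mixed components vanish if and only if the one-form $\ee^{3\phi}\,\tilde*F$ is closed. This form equals $U^{-2}\dd U$, so they do vanish. In terms of $\gamma$, and with $\mu=|\dd U|^2/(2U^2)-\Delta\phi$, the other two formulas read
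\[
\Ric_{00}=\frac\mu U,\qquad (\Ric_{ij})=\Ric(\gamma)-2\,\dd\phi^2+\frac{\dd U^2}{2U^2}-\mu\,\gamma .
\]
Now $\dd\phi=-\dd U/(2U)$, and $\mu=0$ because $U$ is harmonic.
\end{proof}

By continuity, the lemma also holds over an orbifold whenever the total space is a manifold.

We record what the ansatz gives on a cone. Let $\gamma=\dd s^2+s^2\sigma$, where $(\Sigma,\sigma)$ is a closed two-dimensional orbifold with Gauss curvature $K_\sigma$, and let $U=c/s$. Let $\hat\theta$ be a connection over $\Sigma$ with $\dd\hat\theta=-c\,\dd A_\sigma$. In the coordinate $\rho=2\sqrt{cs}$, the metric \eqref{eq:GH} is the cone
\begin{equation}\label{eq:link}
\hat g=\dd\rho^2+\rho^2g_L,\qquad g_L=\tfrac14\big(\sigma+c^{-2}\hat\theta^2\big).
\end{equation}
Here $g_L=\sigma/4+\eta^2$ with $\dd\eta=-2\,\dd A_{\sigma/4}$. By O'Neill's formulas, the curvature operator of $g_L$ has eigenvalues
\begin{equation}\label{eq:eigen}
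1,\qquad 1,\qquad 4K_\sigma-3 .
\end{equation}

One family of these cones can be filled in explicitly with Calabi's ansatz \cite{Cal}.

\begin{lemma}[A filling with quasi-positive Ricci curvature]\label{lem:calabi}
Let $0<\lambda<1$, and let $\hat g$ be the cone \eqref{eq:link} over $\R\mathbb P^3$ given by $\sigma=\lambda^2g_{\Sf^2}$ and $c=\lambda^{-2}$. There is a complete metric on $T^*\Sf^2$ that has quasi-positive Ricci curvature and equals $\hat g$ outside a compact set.
\end{lemma}

\begin{proof}
Here $\dd\hat\theta=-\dd A_{\Sf^2}$. For $\tau>1$ consider the K\"ahler metric
\[
\frac{\dd\tau^2}{\varphi(\tau)}+\varphi(\tau)\,\hat\theta^2+\tau\,g_{\Sf^2},\qquad \varphi(\tau)=\frac1\tau\int_1^\tau2s\,\psi(s)\,\dd s .
\]
Its Ricci tensor has the two double eigenvalues $-\psi'$ and $(1-\psi)/\tau$; see \cite{HS}. Choose a smooth nonincreasing $\psi$, equal to $1$ near $\tau=1$ and to $\lambda^2$ for large $\tau$, such that
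\[
\int_1^{+\infty}2s\,\big(\psi(s)-\lambda^2\big)\,\dd s=\lambda^2 .
\]
This is possible because the integral takes every positive value as $\psi$ varies. Then $\Ric\geq0$, and $\Ric>0$ wherever $\psi'<0$.

Near $\tau=1$ we have $\varphi=\tau-1/\tau$. This is the Eguchi--Hanson metric, which closes up smoothly over the zero section since $\varphi'(1)=2$. For large $\tau$ we have $\varphi=\lambda^2\tau$, and the substitution $\tau=\lambda^2\rho^2/4$ gives $\hat g$.
\end{proof}

\subsection{Smoothing cones and corners}
We use two results from the literature.

\begin{theorem}[Deruelle \cite{Der}]\label{thm:deruelle}
Let $(L,g_L)$ be a smooth, closed, simply connected manifold with curvature operator at least $1$. There is a complete expanding gradient Ricci soliton with nonnegative curvature operator that is asymptotic to the cone over $(L,g_L)$, in the $\CC^k$ sense for every $k$.
\end{theorem}

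\begin{theorem}[Perelman \cite{Per}; see \cite{BWW} for a detailed proof]\label{thm:perelman}
Let two Riemannian manifolds with positive Ricci curvature be glued by an isometry of their compact boundaries. Suppose that the sum of the two second fundamental forms is positive definite, with the convention that the boundary of a Euclidean ball has positive second fundamental form. Then the glued metric can be changed in an arbitrarily small neighbourhood of the interface into a smooth metric with positive Ricci curvature.
\end{theorem}

\section{Nonnegative Ricci curvature with a flat end}\label{sec:flat}

This section is devoted to Theorem \ref{thm:flat}. Let $G\cong\Z_2\times\Z_2$ be the group of diagonal matrices in $\mathrm{SO}(3)$. The flat orbifold $\R^3/G$ is the double of the octant $\{y_1,y_2,y_3\geq0\}$ along its boundary. It has cone angle $\pi$ along the three edges, and its link $\Sf^2/G$ has area $\pi$. By a \emph{teardrop} we mean a two-sphere with exactly one orbifold point, of order two.

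\begin{proposition}[The base]\label{prop:base}
There is a complete length space $N$, homeomorphic to $\R^3$, with four distinguished points $p_0,\dots,p_3$ and the following properties.
\begin{enumerate}
\item[(i)] The complement $N'$ of these points is a smooth Riemannian orbifold, with metric $\gamma$ and $\Ric(\gamma)\geq0$. Its singular set consists of three disjoint half-lines of order two, running from $p_1,p_2,p_3$ to infinity.
\item[(ii)] Near $p_i$ the metric is a cone $\dd s^2+s^2\sigma_i$ over a link $(\Sigma_i,\sigma_i)$. The link $\Sigma_0$ is a round sphere of radius $\lambda<1$. The links $\Sigma_1,\Sigma_2,\Sigma_3$ are teardrops with Gauss curvature at least $1$.
\item[(iii)] Outside a compact set, $N$ is isometric to the complement of a ball in $\R^3/G$.
\item[(iv)] The cyclic permutation of the coordinates on this end extends to an isometry of $N$ that fixes $p_0$ and permutes $p_1,p_2,p_3$.
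\end{enumerate}
\end{proposition}

\begin{proof}
We first smooth the vertex and the edges of $\R^3/G$. We then let each smoothed edge shrink conically back to a singular one.

\step{1}{A convex hypersurface}
Let $\zeta\in\CC^\infty(\R)$ vanish on $[0,+\infty)$ and satisfy $\zeta''>0$ on $(-\infty,0)$. Let $\gamma_0$ and $\sigma$ be the induced metrics on
\begin{align*}
N_0&=\{\zeta(x_1)+\zeta(x_2)+\zeta(x_3)+z^2=1\}\subset\R^4,\\
\Sigma&=\{\zeta(x_1)+\zeta(x_2)+z^2=1\}\subset\R^3 .
\end{align*}
These are smooth complete convex hypersurfaces, diffeomorphic to $\R^3$ and $\R^2$. Their sectional curvatures are nonnegative, and positive where all the $x_i$ are negative. In particular $\gamma_0$ has quasi-positive Ricci curvature.

On the plane curve $\mathcal C=\{\zeta(x)+z^2=1\}$, let $y(x)$ be the arclength from the point with $z=0$ to a point with abscissa $x$. Then $y(x)=x+\ell$ for $x\geq0$, for some $\ell>0$. Put $y_i=y(x_i)$. The part of $N_0$ where $x_2,x_3\geq0$ is the flat product $\mathcal C\times[0,+\infty)^2$, and similarly for the other pairs of indices. Use $(y_1,y_2,y_3)$ as coordinates on each of the halves $\{z\geq0\}$ and $\{z\leq0\}$. This identifies the region of $N_0$ where at least two $x_i$ are nonnegative, isometrically, with the region of $\R^3/G$ where at least two $y_i$ are at least $\ell$. In the same way, $\Sigma$ is identified outside a compact set with $\{|w|>2\ell\}\subset\R^2/\{\pm1\}$. For $a\geq2\ell$ we denote by $\{|w|\leq a\}$ the disc of $\Sigma$ bounded by $\{|w|=a\}$.

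Each \emph{leg} $\{x_i\geq0\}$ of $N_0$ is the Riemannian product $\Sigma\times[\ell,+\infty)$. We use the coordinates $(w,y)$ on it, with $y=y_i$.

\step{2}{Large teardrops}
Write $v$ for the coordinate $w$ on a second copy of $\Sigma$. For $j$ large, consider on $\{|v|\leq\pi j\}\subset\R^2/\{\pm1\}$ the metric
\[
\sigma_j^{\rm sph}=\dd|v|^2+j^2\sin^2(|v|/j)\,\dd\vartheta^2,\qquad \vartheta\in\R/\pi\Z .
\]
This is the quotient of the round sphere of radius $j$ by a half-turn. Keep it on $\{|v|\geq4\ell\}$, use $\sigma$ on the disc $\{|v|\leq3\ell\}\subset\Sigma$, and interpolate with a fixed cut-off function. We obtain a metric $\sigma_j'$ on a teardrop, with $\sigma'_j-\sigma=O(j^{-2})$ in $\CC^\infty_{\rm loc}(\Sigma)$.

Apply Lemma \ref{lem:spread} on $(\Sigma,\sigma)$ with $K=\{|v|\leq4\ell\}$ and a disc $B\subset K$ of positive curvature. Let $f$ be the resulting function, and fix $b\geq\max\{8\ell,1\}$ such that $f=0$ on $\{|v|\geq b\}$. The metric $\tilde\sigma_j=\ee^{-2f/j}\sigma_j'$ has Gauss curvature
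\[
\ee^{2f/j}\big(K_{\sigma_j'}+j^{-1}\Delta_{\sigma_j'}f\big).
\]
For large $j$, the bracket is bounded below by a positive constant on $B$, by $cj^{-1}-Cj^{-2}$ on $K\smallsetminus B$, and by $j^{-2}$ elsewhere. Since $f\geq0$, we conclude that
\begin{equation}\label{eq:teardrop}
K_{\tilde\sigma_j}\geq j^{-2},\qquad \tilde\sigma_j=\sigma_j^{\rm sph}\ \text{ on }\{|v|\geq b\},\qquad \tilde\sigma_j\to\sigma\ \text{ in }\CC^\infty_{\rm loc}(\Sigma).
\end{equation}

\step{3}{Closing the legs}
Let $C_j$ be the cone $\dd s^2+(s/j)^2\tilde\sigma_j$. Its link is a teardrop with Gauss curvature at least $1$, so its Ricci curvature is nonnegative. The polar coordinates
\begin{equation}\label{eq:polar}
w=s\sin(|v|/j)\,\frac v{|v|},\qquad y=j-s\cos(|v|/j)
\end{equation}
embed the part $\{|v|\geq b\}$ of $C_j$ isometrically in $(\R^2/\{\pm1\})\times\R$. The vertex goes to $(0,j)$ and the singular half-line goes to $\{w=0,\,y>j\}$. The image omits only a narrow solid cone around $\{w=0,\,y<j\}$. For large $j$, the portion of that solid cone with $y\geq0$ lies in $\{|w|<2b\}$.

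Put $y'=j-s$. By \eqref{eq:teardrop}, in the coordinates $(v,y')$ the metric of $C_j$ converges smoothly to $\sigma+\dd y'^2$ on compact subsets of $\Sigma\times\R$. The map $(v,y')\mapsto(w,y)$ given by \eqref{eq:polar} converges smoothly to the identity on compact subsets of $\{|v|\geq b/2\}$. Interpolate it with the identity across $\{b/2\leq|v|\leq b\}$, and extend it by the identity over the disc. The resulting maps $\Psi_j$ converge to the identity in $\CC^\infty_{\rm loc}(\Sigma\times\R)$. In particular, for large $j$ they are embeddings of any given compact set.

In each leg, replace the tube $\{|w|<3b,\ y>10b\}$ by the corresponding part of $C_j$. The two are attached by \eqref{eq:polar} along the side and by $\Psi_j$ near the bottom. The three tubes are disjoint. Across $\{10b\leq y\leq11b\}$, pass from $\gamma_0$ to the cone metric with a fixed cut-off function of $y$. This gives a smooth metric, because the two metrics coincide where $|w|\geq2b$. The vertices of the three cones are the points $p_1,p_2,p_3$.

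Finally, let $p_0$ be the point of $\{z>0\}$ with $y_1=y_2=y_3=5b$. The unit ball about $p_0$ is Euclidean and misses the tubes. In it, use the metric $\dd s^2+\lambda^2s^2g_{\Sf^2}$ for $s\leq1/2$, with $\lambda=1-1/j$, and interpolate radially with $\gamma_0$ across $\{1/2\leq s\leq1\}$.

\step{4}{Restoring the curvature bound}
Let $(N_j,\gamma_j)$ be the space so obtained. It has all the stated properties, except that its Ricci curvature may be negative in the interpolation regions. These lie in a fixed compact subset of $X=N_0\smallsetminus\{p_0\}$. Through the maps $\Psi_j$ we have $\gamma_j\to\gamma_0$ in $\CC^\infty_{\rm loc}(X)$, equivariantly under the cyclic permutation.

Apply Proposition \ref{prop:absorb} to $(X,\gamma_0)$ and the orbifolds $N_j\smallsetminus\{p_0,\dots,p_3\}$. It gives an invariant $h\in\CC_c^\infty(X)$ such that $\gamma=\ee^{-2h}\gamma_j$ has nonnegative Ricci curvature for large $j$. For large $j$ the support of $h$ avoids the four points and the singular half-lines, so the other properties are preserved.
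\end{proof}

We now apply the Gibbons--Hawking ansatz to a potential with poles at the four conical points. As in \cite{BFM2}, its leading coefficient at infinity is the flux divided by the area of the link. We also need the size of the remainder, and this is where the symmetry of $N$ enters.

\begin{proposition}[Asymptotic behaviour of the Gibbons--Hawking metric]\label{prop:total}
There is a connected smooth four-manifold $(M',g')$ with $\Ric\geq0$ that has exactly five ends, each modelled on a cone $\hat g$ of the form \eqref{eq:link}.
\begin{enumerate}
\item[(i)] On four ends $E_0,\dots,E_3$ we have $g'-\hat g=O_2(\rho^2)$ as $\rho\to0$. The cone of $E_0$ is that of Lemma \ref{lem:calabi}. The links of $E_1,E_2,E_3$ are diffeomorphic to $\Sf^3$ and have curvature operator at least $1$.
\item[(ii)] On the fifth end $E_\infty$ we have $g'-\hat g=O_2(\rho^{-6})$ as $\rho\to+\infty$. Its link is a manifold $\Sf^3/\Gamma$ of constant curvature $1$, with $|\Gamma|=56$.
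\end{enumerate}
\end{proposition}

\begin{proof}
Let $(N,\gamma)$ be as in Proposition \ref{prop:base}, with a fixed orientation.

\step{1}{The potential}
Let $s_i$ be the distance from $p_i$, and define $c_i$ by
\[
c_0\,|\Sigma_0|=4\pi,\qquad c_i\,|\Sigma_i|=\pi\quad(i=1,2,3).
\]
In particular $c_0=\lambda^{-2}$. Let $U_0$ be the sum of the functions $c_i/s_i$, each cut off within the conical neighbourhood of $p_i$. Then $\Delta U_0$ is smooth and compactly supported in $N'$.

The space $N$ is locally bi-Lipschitz to $\R^3$ and agrees with $\R^3/G$ near infinity, so it supports the Sobolev Inequality. Hence $\Delta U_1=-\Delta U_0$ has a weak solution on $N$ with $U_1\in L^6$ and $\dd U_1\in L^2$. This solution is smooth in the orbifold charts of $N'$. By the De Giorgi--Moser estimates it is bounded and tends to zero at infinity. Therefore $U=U_0+U_1$ is harmonic on $N'$, and it is positive by the Maximum Principle. By averaging we may assume that $U$ is invariant under the cyclic symmetry.

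Interior estimates on dyadic annuli give
\begin{equation}\label{eq:Utip}
\big|\D^k(U-c_i/s_i)\big|\leq C_k\,s_i^{-k}\qquad\text{near }p_i .
\end{equation}
So the integral of $*\dd U$ over a small link is $-4\pi$ at $p_0$ and $-\pi$ at each of the other three points. Over a large cross-section of the end it is therefore $-7\pi$.

On the end, $U$ lifts to a harmonic function outside a ball of $\R^3$ that vanishes at infinity. The lift is invariant under $G$ and under cyclic permutations. No nonzero linear form is $G$-invariant. A $G$-invariant quadratic form is diagonal, so it vanishes if it is also cyclically invariant and harmonic. The expansion of $U$ in spherical harmonics thus has no terms of degree one or two. Since $|\Sf^2/G|=\pi$, writing $s=|y|$ we find
\begin{equation}\label{eq:Uinf}
\big|\D^k(U-7/s)\big|\leq C_k\,s^{-4-k}\qquad\text{as }s\to+\infty .
\end{equation}

\step{2}{The circle bundle}
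A teardrop is the quotient of $\Sf^3\subset\mathbb C^2$ by the circle action with weights $(1,2)$. The curvature of this orbifold circle bundle has integral $\pm\pi$, and that of $\R\mathbb P^3\to\Sf^2$ has integral $\pm4\pi$. Reversing the actions if necessary, we obtain bundles over $\Sigma_0,\dots,\Sigma_3$ whose curvatures have the same integrals as $*\dd U$.

Let $l_1,l_2,l_3$ be the singular half-lines, and let $l_0$ be the half-line from $p_0$ to infinity along the diagonal. Choose disjoint tubular neighbourhoods of these, and remove the points $p_i$. We obtain open sets $W_i\cong\Sigma_i\times\R$ in which $l_i$ corresponds to $\{\text{point}\}\times\R$. Each $W_i\smallsetminus l_i$ is a contractible manifold, and so is $W=N'\smallsetminus\bigcup_il_i$. Pull the four bundles back to the sets $W_i$. They are trivial over $W_i\smallsetminus l_i$, so they can be glued to the trivial bundle over $W$. The total space $M'$ is a smooth connected manifold, because over $W_i$ it is $\Sf^3\times\R$ or $\R\mathbb P^3\times\R$.

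By the Mayer--Vietoris sequence, $H^2(N';\R)\cong\bigoplus_iH^2(\Sigma_i;\R)$. The closed form $*\dd U$ therefore represents the curvature class of $M'\to N'$, and there is a connection $\theta$ with $\dd\theta=*\dd U$. By Lemma \ref{lem:GH}, the smooth metric $g'=U\gamma+U^{-1}\theta^2$ has nonnegative Ricci curvature.

\step{3}{The five ends}
On each end of $N'$ the metric $\gamma$ is a cone and $U=c/s+U'$, with $U'$ controlled by \eqref{eq:Utip} or \eqref{eq:Uinf}. The bundle is pulled back from the link, over which it has a connection $\hat\theta$ with $\dd\hat\theta=-c\,\dd A$. Let $\omega_t$ denote the dilation by $t$, and let $\beta$ be the contraction of the closed form $*\dd U'$ with $s\partial_s$. Set
\[
\alpha=\int_0^1\omega_t^*\beta\,\frac{\dd t}t\quad\text{near }p_i,\qquad
\alpha=-\int_1^{+\infty}\omega_t^*\beta\,\frac{\dd t}t\quad\text{near infinity}.
\]
These integrals converge, and $\dd\alpha=*\dd U'$ by Cartan's formula. Moreover $|\D^k\alpha|_\gamma$ is $O(s^{-k})$ near $p_i$ and $O(s^{-4-k})$ near infinity.

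The form $\theta-\hat\theta-\alpha$ is closed. It is exact, since the links have no first real cohomology. After a bundle automorphism we may thus assume that $\theta=\hat\theta+\alpha$. Now $U$ has relative error $sU'/c$ with respect to $c/s$, and $|U^{-1/2}\alpha|_{\hat g}\leq Cs|\alpha|_\gamma$. The derivatives satisfy the corresponding scale-invariant bounds. Hence $g'-\hat g$ is $O_2(s)$ near $p_i$ and $O_2(s^{-3})$ near infinity. These are the stated rates, because $\rho^2=4cs$.

The assertions about the curvature of the links follow from \eqref{eq:eigen}. At infinity $K_\sigma=1$, so the link is a connected closed manifold of constant curvature $1$. By \eqref{eq:link} with $c=7$, its volume is $\frac\pi4\cdot\frac{2\pi}{14}=\frac{|\Sf^3|}{56}$.
\end{proof}

The Ricci tensor of $g'$ vanishes along the fibres, so it is not yet quasi-positive. The filling of $E_0$ provides the missing positivity, which we then use at the other four ends.

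\begin{proof}[Proof of Theorem \ref{thm:flat}]
We modify $(M',g')$ in four steps.

\step{1}{Filling $E_0$}
Let $(X,g_X)$ be the manifold of Lemma \ref{lem:calabi}, with $g_X=\hat g$ on $\{\rho\geq\rho_1\}$. After dilating the coordinate $\rho$, the metrics $j^2g'$ on $E_0$ converge to $\hat g$ in $\CC^2$ on compact subsets of the cone. Glue the compact part $\{\rho\leq2\rho_1\}$ of $X$ to $(M',j^2g')$, interpolating with a fixed cut-off function in $K=\{\rho_1\leq\rho\leq2\rho_1\}$.

The glued metrics converge to $g_X$ in $\CC^2_{\rm loc}(X)$ and have $\Ric\geq0$ outside $K$. By Proposition \ref{prop:absorb}, for large $j$ a compactly supported conformal change gives them quasi-positive Ricci curvature. Fix such a $j$ and undo the scaling. The ends $E_1,E_2,E_3,E_\infty$ are unchanged.

\step{2}{Straightening the other ends}
We have $\rho^2=o(\rho)$ as $\rho\to0$ and $\rho^{-6}=o(\rho^{-5})$ as $\rho\to+\infty$. So Lemma \ref{lem:straight} applies to each of the four remaining ends in turn. A constant multiple of a cone metric is isometric to the same cone. We thus obtain a manifold $(M'',g'')$ with quasi-positive Ricci curvature that is exactly conical near its four ends. In particular it is flat near infinity.

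\step{3}{Filling $E_1,E_2,E_3$}
Choose $\rho_2$ such that $g''$ is conical on $\{\rho\leq2\rho_2\}$ in these three ends. Their links satisfy the assumptions of Theorem \ref{thm:deruelle}. Multiply the metrics of the corresponding solitons by $j^{-2}$, so that they converge smoothly to the cones away from the vertices. Glue them to $M''$ by a fixed cut-off function in the annuli $\{\rho_2\leq\rho\leq2\rho_2\}$.

The resulting manifolds are smooth and complete, and they have $\Ric\geq0$ outside the three annuli. Their metrics converge to $g''$ in $\CC^2_{\rm loc}(M'')$. Proposition \ref{prop:absorb} now gives a smooth complete manifold $(M,g)$ with quasi-positive Ricci curvature that agrees with $\R^4/\Gamma$ outside a compact set.

\step{4}{Pinching}
Let $K\subset M$ be a compact set outside which $g$ is flat, and let $B\subset K$ be a ball on which $\Ric>0$. Take $f$ from Lemma \ref{lem:spread} and $t>0$ small. Then $\ee^{-2tf}g$ has positive Ricci curvature on $K$, so it is Ricci-pinched there by compactness. Outside $K$, its Ricci tensor lies between $\frac t2\LL_gf$ and $t\LL_gf$ by \eqref{eq:conformal2}, and $\LL_gf\geq c|\LL_gf|\,g$. Hence $\ee^{-2tf}g$ is Ricci-pinched on all of $M$. It equals $g$ outside the support of $f$.
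\end{proof}

\section{Ricci-pinched manifolds in every dimension}\label{sec:pinched}

We now deduce Theorem \ref{thm:main}. From the four-dimensional example we extract a compact piece with positive Ricci curvature whose boundary is more convex than a cross-section of the flat cone. This excess of convexity lets us attach Ricci-flat ends to its products with spheres.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(M,g)$ and $\Gamma$ be as in Theorem \ref{thm:flat}, and let $(L,g_L)$ be $\Sf^3/\Gamma$ with its metric of constant curvature $1$.

\step{1}{Dimension four}
Suppose that $g$ is the flat cone metric on $\{\rho\geq\rho_0\}$. Let $K$ be the compact domain bounded by $\{\rho=\rho_0\}$, and let $B\subset K$ be a ball on which $\Ric>0$. Let $v\in\CC^\infty(M)$ agree outside $K$ with the function of Lemma \ref{lem:pinch}, for $r=\rho-\rho_0$. Take $f$ from Lemma \ref{lem:spread}.

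For a large constant $A$, the function $h=v+Af$ satisfies $\LL_gh\geq g$ on $K\smallsetminus B$. Hence $\LL_gh$ is positive definite on $M\smallsetminus B$, and $\LL_gh\geq c|\dd h|^2g$ there. So $\ee^{-2th}g$ has positive Ricci curvature everywhere for small $t$. Outside a compact set it equals $\ee^{-2tv}g$, and Lemma \ref{lem:pinch} gives the pinching and \eqref{eq:asymptotic-pinching}. The metric approaches the flat cone exponentially fast, with all derivatives. This proves the theorem for $n=4$.

A far cross-section of this metric is a copy of $L$ of radius $\rho\,\ee^{-tv}$, with principal curvatures $\ee^{tv}(\rho^{-1}+t\Lambda v)$. Cut along it and rescale. We obtain a compact four-manifold $(Y,g_Y)$ with
\begin{equation}\label{eq:core}
\Ric(g_Y)>0,\qquad \partial Y=(L,g_L),\qquad \mathrm{II}_{\partial Y}=\kappa\,g_L\quad\text{for a constant }\kappa>1 .
\end{equation}
Let $\phi$ solve $\Delta\phi=-1$ on $Y$, with $\phi=0$ on $\partial Y$. By the Hopf Lemma its outward normal derivative is negative.

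\step{2}{Dimension five}
Fix $\mu>0$ with $\sqrt{1+\mu}<\kappa$. On $[1,+\infty)\times L\times\Sf^1$ consider
\[
g_{\rm ext}=\frac{\dd a^2}{1+\mu a^{-2}}+a^2g_L+\frac{1+\mu a^{-2}}{1+\mu}\,\dd\vartheta^2 .
\]
This is a quotient of the Riemannian Schwarzschild metric of negative mass, so it is Ricci-flat. Its boundary has the metric $g_L+\dd\vartheta^2$. With respect to the normal pointing to infinity, the principal curvatures are $\sqrt{1+\mu}$ along $L$ and $-\mu/\sqrt{1+\mu}$ along $\Sf^1$.

On $Y\times\Sf^1$ take $g_{\rm int}=g_Y+(1+\delta\phi)^2\dd\vartheta^2$. Its Ricci tensor is $\Ric(g_Y)-\delta\,\D^2\phi/(1+\delta\phi)$ along $Y$, and has the eigenvalue $\delta/(1+\delta\phi)$ along $\Sf^1$. It is therefore positive for small $\delta>0$. The boundary metric is again $g_L+\dd\vartheta^2$, with principal curvatures $\kappa$ along $L$ and $O(\delta)$ along $\Sf^1$. For small $\delta$ these are strictly larger than those of $g_{\rm ext}$.

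Replace $g_{\rm ext}$ by $\ee^{-2t(v-1)}g_{\rm ext}$, with $v$ as in Lemma \ref{lem:pinch}. The boundary metric does not change, and for small $t$ the strict inequalities persist. Theorem \ref{thm:perelman} then gives a complete metric with positive Ricci curvature on the union, which is diffeomorphic to $M\times\Sf^1$. It is Ricci-pinched, by Lemma \ref{lem:pinch} on the end and by compactness elsewhere. It has bounded curvature and is uniformly equivalent to the product $g+\dd\vartheta^2$. Its lift to $M\times\R$ has the same properties, and so it has Euclidean Volume Growth.

\step{3}{Ricci-flat ends in dimension $n\geq6$}
Write $n=4+k$ with $k\geq2$, and put $m=n-1$. On $[0,+\infty)\times L\times\Sf^k$ we look for a Ricci-flat metric
\[
g_{\rm ext}=\dd r^2+a_1(r)^2g_L+a_2(r)^2g_{\Sf^k}.
\]
This system was studied by B\"ohm \cite{Boh}, and we use his Lyapunov function. Set $\kappa_i=a_i'/a_i$, $H=3\kappa_1+k\kappa_2$, $\lambda_1=2$ and $\lambda_2=k-1$. The equations are
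\begin{equation}\label{eq:ODE}
\kappa_i'+H\kappa_i=\frac{\lambda_i}{a_i^2},\qquad
Z:=H^2-3\kappa_1^2-k\kappa_2^2-\frac{3\lambda_1}{a_1^2}-\frac{k\lambda_2}{a_2^2}=0 .
\end{equation}
The first two imply $Z'=-2HZ$, so it is enough to impose $Z=0$ at $r=0$. We take
\[
a_1(0)=1,\qquad a_2(0)=b,\qquad \kappa_2(0)=0,\qquad \kappa_1(0)=\Big(1+\frac{k(k-1)}{6b^2}\Big)^{1/2},
\]
with $b$ so large that $\kappa_1(0)<\kappa$.

By \eqref{eq:ODE}, both $\kappa_i$ are positive for $r>0$, and $H'=-3\kappa_1^2-k\kappa_2^2$ lies in $[-H^2,0]$. So the $\kappa_i$ are bounded, the $a_i$ increase, the solution exists for all $r\geq0$, and $\int_0^{+\infty}H\,\dd r=+\infty$.

Put $x_i=\kappa_i/H$, $y_i=1/(a_iH)$ and $q=3x_1^2+kx_2^2$. With a dot denoting $H^{-1}\dd/\dd r$, we have
\[
\dot x_i=\lambda_iy_i^2-(1-q)\,x_i,\qquad \dot y_i=(q-x_i)\,y_i .
\]
The trajectory is bounded, since $q+3\lambda_1y_1^2+k\lambda_2y_2^2=1$. Because $3x_1+kx_2=1$, the logarithmic derivative of $y_1^3y_2^k$ equals $mq-1$. This is nonnegative, and vanishes only when $x_1=x_2=1/m$. On the limit set of the trajectory $y_1^3y_2^k$ is a positive constant. Hence $x_i=1/m$ there, and then $\lambda_iy_i^2=(m-1)/m^2$. The limit set is thus a single point.

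Since $(1/H)'=q\to1/m$, we conclude that
\[
r\kappa_i\to1,\qquad \frac{a_i}r\to\Big(\frac{\lambda_i}{m-1}\Big)^{1/2}.
\]
Differentiating \eqref{eq:ODE} gives the corresponding limits for all higher derivatives. So $g_{\rm ext}$ is $\CC^j$-Asymptotically Conical for every $j$, with link $L\times\Sf^k$.

\step{4}{Dimension $n\geq6$}
On $Y\times\Sf^k$ take $g_{\rm int}=g_Y+(b-\delta\phi)^2g_{\Sf^k}$. It has positive Ricci curvature for $\delta=0$, by \eqref{eq:core} and since $k\geq2$, and hence also for small $\delta>0$. Its boundary is isometric to that of $g_{\rm ext}$. Its principal curvatures are $\kappa>\kappa_1(0)$ along $L$. Along $\Sf^k$ they are positive, and so larger than $\kappa_2(0)=0$.

As in Step 2, replace $g_{\rm ext}$ by $\ee^{-2t(v-1)}g_{\rm ext}$ and apply Theorem \ref{thm:perelman}. This gives a complete Ricci-pinched metric with positive Ricci curvature on $M\times\Sf^k$, which satisfies \eqref{eq:asymptotic-pinching}. The conformal factor tends to a constant exponentially fast, so the metric is $\CC^j$-Asymptotically Conical for every $j$. In particular it has bounded curvature and Euclidean Volume Growth.
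\end{proof}

The optimality of \eqref{eq:asymptotic-pinching} comes from a Poho\v zaev-type use of the contracted Bianchi identity.

\begin{proof}[Proof of Proposition \ref{prop:optimal}]
We work where $\rho$ is large. Taking the trace of the assumption gives $\Sc\geq0$. Every eigenvalue of $\Ric$ then lies between $\Sc/(2(n-1))$ and $\Sc/2$. So the divergence-free tensor $T=\frac12\Sc\,g-\Ric$ satisfies
\[
0\leq T\leq\frac{\operatorname{tr}T}{n-1}\,g,\qquad \operatorname{tr}T=\frac{n-2}2\,\Sc=O(\rho^{-2}).
\]
Let $\nu=\D\rho/|\D\rho|$ and
\[
J(r)=\int_{\{\rho=r\}}T(\rho\,\D\rho,\nu)\,\dd A\ \geq0 .
\]
We have $|\D\rho|=1+o(1)$ and $\D(\rho\,\D\rho)=g+o(1)$. The Divergence Theorem and the coarea formula give
\[
J'(r)=(1+o(1))\int_{\{\rho=r\}}\operatorname{tr}T\,\dd A\ \geq\ \frac{n-1-o(1)}r\,J(r).
\]
If $J$ were positive at some large radius, it would grow at least like $r^{n-3/2}$. This contradicts $J=O(r^{n-2})$. Hence $J$ and $J'$ vanish for large $r$. It follows that $\Sc=0$, and then $\Ric=0$, outside a compact set.
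\end{proof}

Two questions remain open. Our five-dimensional example is not Asymptotically Conical with a smooth link, and we do not know whether such an example exists. Moreover, while the pinching at infinity is optimal, the global constant $\varepsilon$ in Theorem \ref{thm:main} is small and not explicit. We do not know the supremum of the constants that can occur.

\end{document}
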